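\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{const}[defi]{Construction}
\newtheorem{rmk}[defi]{Remark}
\newtheorem{notat}[defi]{Notation}
\newtheorem*{conv}{Convention}
\newtheorem*{plan}{Organization of the paper}
\theoremstyle{plain}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lmm}[defi]{Lemma}
\newtheorem*{thm2}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\wE}{\widetilde{E}}
\newcommand{\wWh}{\widetilde{Wh}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\hofib}{hofib}
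\DeclareMathOperator{\sign}{sign}

\title{From the manifold calculus tower in codimension two\\ to the Alexander polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine what the Goodwillie--Weiss tower remembers about a long knot $\R^{d}\to\R^{d+2}$, for every $d\geq 2$. Up to parametrization, two knots agree at all stages if and only if they have the same Alexander polynomial, the same signature when $d\equiv 3 \pmod 4$, and the same value of a mod $2$ invariant of the double branched cover when $d\equiv 2\pmod 4$. For $d\geq 3$, we compute the limit of the groups of components of the tower and we show that knots are dense in it.
\end{abstract}

\section*{Introduction}

Let $Emb_{c}(\R^{d}\,;\,\R^{n})$ be the space of long embeddings and let $\overline{Emb}_{c}(\R^{d}\,;\,\R^{n})$ be its homotopy fiber over the space of long immersions. Manifold calculus \cite{We,GW} approximates these spaces by towers whose stages have a description in terms of the little cubes operads. Building on \cite{DH,AT}, Boavida de Brito and Weiss \cite{BW}, and Ducoulombier and Turchin \cite{DT}, prove that
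\begin{equation}\label{deloop}
T_{k}\overline{Emb}_{c}(\R^{d}\,;\,\R^{n})\simeq \Omega^{d+1}\,T_{k}Operad^{h}(T_{k}(\mathcal{C}_{d})\,;\,T_{k}(\mathcal{C}_{n})).
\end{equation}
Ducoulombier \cite{Du} gives a relative version governed by the Swiss-Cheese operad. Such formulas become statements about embeddings through the convergence theorem of Goodwillie, Klein and Weiss \cite{GW,GK}, which requires $n-d>2$. However, (\ref{deloop}) also holds in codimension two, where knot theory is richest. There the tower is a source of knot invariants, and the basic question is which knots it tells apart.

Partial answers are known for $d\geq 2$. Fresse, Turchin and Willwacher \cite{FTW} express the rational homotopy of the operadic mapping spaces by hairy graphs, and in codimension two an infinite family of one-loop graphs lies in the degree of knot invariants. The Bott--Cattaneo--Rossi integrals \cite{CR} attached to one-loop graphs are related to the Alexander polynomial by Watanabe \cite{Wat} and Leturcq \cite{Let}. Habiro, Kanenobu and Shima \cite{HKS,HS} show that a combinatorial theory of finite type invariants of ribbon $2$-knots reduces to the Alexander polynomial. These results are rational, or concern ribbon knots and another notion of finite type. They do not say when two given knots have the same image in the tower.

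We answer this question integrally and for all knots. Write $x=t-1$ and $W=1+x^{2}\Z[[x]]$, a group with the involution $\bar{t}=t^{-1}$. For a long knot $K$, let $\Delta_{K}\in W$ be the normalized alternating product of its Alexander polynomials. If $d\equiv 3\pmod 4$, let $\sign(K)$ be the signature of a Seifert manifold. If $d\equiv 2\pmod 4$, let $\Sigma_{2}(K)$ be the double cover of $S^{d+2}$ branched along $K$, and define $\varepsilon(K)\in \Z/2$ by
$$
\varepsilon(K)=0\quad\Longleftrightarrow\quad \prod_{i=1}^{d/2}|H_{i}(\Sigma_{2}(K)\,;\,\Z)|\equiv \pm 1 \pmod 8 .
$$

\begin{thm2}[Theorem \ref{classification}]
Let $K$ and $K'$ be long knots $\R^{d}\to\R^{d+2}$ with $d\geq 2$. Some reparametrization of $K$ has the same image as $K'$ in $\pi_{0}T_{k}Emb_{c}(\R^{d}\,;\,\R^{d+2})$ for every $k$ if and only if
\begin{itemize}[label=$\blacktriangleright$, itemsep=0pt]
\item $\Delta_{K}=\Delta_{K'}$,
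\item $\sign(K)=\sign(K')$, in the case $d\equiv 3\pmod 4$,
\item $\varepsilon(K)=\varepsilon(K')$, in the case $d\equiv 2\pmod 4$.
\end{itemize}
\end{thm2}

\noindent This classification follows from a computation of the target. Let $a(\rho)\in\Z/2$ be the coefficient of $x^{2}$ in $\rho\in W$, and set
\begin{equation}\label{Ad}
\A_{d}:=\left\{
\begin{array}{ll}
\{\rho\in W \mid \rho\bar{\rho}=1\} & \text{if $d$ is odd,}\\[2pt]
\{\rho\in W \mid \rho=\bar{\rho}\} & \text{if $4\,|\,d$ and the Kervaire sphere of dimension $d+1$ is standard,}\\[2pt]
\{\rho\in W \mid \rho=\bar{\rho},\ a(\rho)=0\} & \text{otherwise.}
\end{array}\right.
\end{equation}

\begin{thm2}[Theorem \ref{group}]
Let $d\geq 3$. Long knots are dense in $\lim_{k}\pi_{0}T_{k}Emb_{c}(\R^{d}\,;\,\R^{d+2})$, and there is an exact sequence of abelian groups
$$
0\longrightarrow W/\A_{d}\longrightarrow \lim_{k}\pi_{0}T_{k}Emb_{c}(\R^{d}\,;\,\R^{d+2})\longrightarrow \pi_{d+1}(G/O)\longrightarrow 0 .
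$$
For $d=2$, the closure of the set of knots in this limit is isomorphic to $W/\A_{2}$.
\end{thm2}

\noindent The image of a $2$-knot therefore depends only on its Alexander module, so the tower cannot detect exotic $2$-knots. It does detect the spun trefoil, as an element of order two. The tower also detects the reparametrization of the unknot by every exotic sphere outside the groups $bP_{4m}$, including the Kervaire sphere. For other results on embedding calculus and smooth structures, see \cite{KK}. Our method does not apply to classical knots (see Remark \ref{classical}), for which the density statement is due to Kosanovi\'c \cite{Ko}. For $d=2$ we do not claim density.

The proof uses Goodwillie's punctured knots \cite{GKW,Si}, which bring us back to handle codimension three. We then compare smooth, block and homotopy theoretic data, as Goodwillie and Klein do in \cite{GK}. In codimension two the successive errors do not vanish in the limit, and we compute them. The first is controlled by the stability theorem of Goodwillie, Krannich and Kupers \cite{GKK} and by the algebraic $K$-theory of spaces, and we identify its components with the Alexander torsion of concordances. The second is controlled by surgery. The resulting pattern, a $K$-theoretic term modulo duality extended by a surgery term, is the one found by Weiss and Williams \cite{WW} for diffeomorphisms and by Mu\~noz-Ech\'aniz \cite{ME} for embeddings in codimension at least three.

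\begin{plan}
The \textit{first section} collects the classical invariants and replaces the Taylor tower by a tower of punctured knots. The \textit{second section} computes the components of the corresponding tower of concordances. The \textit{third section} treats block embeddings. The \textit{last section} assembles these results into the two theorems above and derives their consequences.
\end{plan}

\begin{conv}
We set $n=d+2$, $I=[0,1]$, $[k]=\{0,\ldots,k\}$ and $\Lambda=\Z[t^{\pm1}]$. Unless stated otherwise, $d\geq 2$ and $k\geq 1$. Manifolds are smooth. A cube is $c$-cartesian if the map from its initial vertex to the homotopy limit of the others is $c$-connected. The symbol $\holim_{S}$ denotes a homotopy limit over the non-empty subsets $S\subset[k]$.
\end{conv}

\section{Long knots and punctured knots}

We first recall the invariants of knots and concordances, and we determine which series are approximated by Alexander polynomials. We then introduce the model of the tower used in the rest of the paper.

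\subsection{Classical invariants}

\begin{notat}
Let $N=I^{d}\times D^{2}$, let $P=I^{d}\times \frac12 D^{2}$, and let $C\cong S^{1}\times D^{d+1}$ be the closure of $N\setminus P$. A long knot has a normal framing, unique up to homotopy since $d\geq2$. We thus regard it as an embedding $K:P\to N$ which is standard near $P\cap\partial N$. Its exterior $C_{K}$ has boundary $\partial C$. The unknot is $K_{0}$. A \textit{reparametrization} of $K$ is a knot $K\circ g$ with $g\in Diff_{\partial}(I^{d})$. It is isotopic to $K\#(K_{0}\circ g)$. We write $\Sigma_{g}$ for the twisted $(d+1)$-sphere defined by $g$.

A \textit{concordance} is an embedding $F:P\times I\to N\times I$, standard near $P\times 0\cup (P\cap \partial N)\times I$, which sends $P\times 1$ to $N\times 1$. Its end is a knot $r(F)$, and knots of this form are called \textit{slice}. A long knot of dimension $d+1$ is the same as a concordance with $r(F)=K_{0}$.
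\end{notat}

\begin{defi}
We identify $W$ with $\Z[[x]]^{\times}/\pm t^{\Z}$. Its quotient $W_{k}:=(\Lambda/x^{k+1})^{\times}/\pm t^{\Z}$ is free abelian of rank $k-1$. The exterior $C_{F}$ of a concordance is a homology cobordism on $C$. Hence $C_{*}(C_{F},C\,;\,\Lambda)$ becomes acyclic over $\Z[[x]]$, and it has a torsion $\tau(F)\in W$. This is the alternating product of the orders of the modules $H_{i}(C_{F},C\,;\,\Lambda)$, the exponent being $(-1)^{i+1}$ \cite{Mi68}. For a knot $K$, viewed as a concordance in dimension $d-1$, we set $\Delta_{K}:=\tau(K)$.
\end{defi}

\noindent Both invariants are multiplicative under connected sum. Milnor's duality theorem \cite{Mi62} gives
\begin{equation}\label{duality}
\Delta_{r(F)}=\tau(F)\cdot \overline{\tau(F)}^{\,(-1)^{d+1}}.
\end{equation}

\begin{defi}
The identity of $\partial C$ extends, uniquely up to homotopy, to a homology equivalence $c_{K}:C_{K}\to C$. Its normal invariant in $[C/\partial C\,;\,G/O]$, restricted to the Seifert disc $D^{d+1}\subset C$ of the unknot, is a class $\nu(K)\in\pi_{d+1}(G/O)$. In other words, $\nu(K)$ is the almost framed bordism class of a Seifert manifold of $K$, capped off by means of the parametrization.
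\end{defi}

\noindent The next statement gathers classical results of Kervaire \cite{Ke} and Levine \cite{Le66,Le69}, combined with the Kervaire--Milnor exact sequence \cite{KM}. For $(ii)$ and $(iii)$, note that a concordance ending at $K_{0}\circ g$ is a knotted copy of $\Sigma_{g}$ in $S^{d+3}$ with Alexander polynomial $\tau(F)$.

\begin{thm}\label{known}
\begin{enumerate}[label=$(\roman*)$, leftmargin=*, itemsep=0pt]
\item The invariant $\nu$ is additive and surjective. The surgery obstruction of $\nu(K)$ is $\sign(K)/8$ if $d\equiv 3\pmod 4$, and it is the Arf invariant $a(\Delta_{K})$ if $d\equiv 1\pmod 4$. The classes with zero surgery obstruction are the $\nu(K_{0}\circ g)$. One has $\nu(K_{0}\circ g)=0$ if and only if $\Sigma_{g}\in bP_{d+2}$.
\item If $d$ is even, every knot has a slice reparametrization, and $K_{0}\circ g$ is slice whenever $\Sigma_{g}\in bP_{d+2}$.
\item Let $d\equiv 0\pmod 4$ and $r(F)=K_{0}\circ g$. Then $\Sigma_{g}$ is the standard sphere if $a(\tau(F))=0$, and the Kervaire sphere if $a(\tau(F))=1$. There is such a concordance with $\tau(F)=t-1+t^{-1}$, and one can take $g=id$ if the Kervaire sphere is standard.
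\end{enumerate}
\end{thm}

\begin{lmm}\label{ribbon}
Every element of $W_{k}$ is the torsion of a concordance.
\end{lmm}

\begin{proof}
This is the usual construction of ribbon discs. Represent the element by $p=\sum_{i}\epsilon_{i}t^{j_{i}}$, with $\epsilon_{i}=\pm1$ and $p(1)=1$. Attach to $C\times I$ a $1$-handle, which creates a generator $y$ of the fundamental group, and a $2$-handle along the word $\prod_{i} t^{j_{i}}y^{\epsilon_{i}}t^{-j_{i}}$. Once $P\times I$ is glued back, the attaching circle is homotopic to a circle running once over the $1$-handle. It is isotopic to this circle since $n\geq4$. So the union is $N\times I$, and $P\times I$ is a concordance in it. The relative chain complex of its exterior is $p:\Lambda\to\Lambda$.
\end{proof}

\begin{lmm}\label{epsilon}
If $d\equiv 2\pmod 4$, then $\varepsilon(r(F))=a(\tau(F))$.
\end{lmm}

\begin{proof}
Let $B$ be the double cover of $N\times I$ branched along $F$. It is a $\Z/2$-homology ball of dimension $2h+1$, where $h=n/2$ is even, and $\partial B=\Sigma_{2}(r(F))$. Its reduced homology is the homology of $(C_{F},C)$ with coefficients in $\Z[\frac12]$ twisted by $t=-1$. Therefore $\pm\tau(F)(-1)$ is the alternating product of the orders $|H_{i}(B)|$, $i>0$.

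Let $J$ be the image of $H_{h}(B)$ in $H_{h}(B,\partial B)$. It has odd order and carries a non-singular skew-symmetric linking form, so $|J|$ is a square. Consider the exact sequence
$$
0\to J\to H_{h}(B,\partial B)\to H_{h-1}(\partial B)\to H_{h-1}(B)\to\cdots\to H_{1}(B,\partial B)\to 0 .
$$
Since $|H_{i}(B,\partial B)|=|H_{2h-i}(B)|$, the numbers $\prod_{i>0}|H_{i}(B)|$ and $\prod_{0<i<h}|H_{i}(\partial B)|$ agree up to odd squares, hence modulo $8$. Finally, evaluation at $x=-2$ gives $\tau(F)(-1)\equiv 1+4a(\tau(F))\pmod 8$.
\end{proof}

\begin{pro}\label{realize}
The Alexander polynomials of long knots of dimension $d+1$ lie in the group $\A_{d}$ of (\ref{Ad}), and they fill the image of $\A_{d}$ in each $W_{k}$.
\end{pro}

\begin{proof}
Let $\mathcal{N}_{d}$ be the group of series $\sigma\bar{\sigma}^{(-1)^{d}}$ with $\sigma\in W$. We claim that
$$
\mathcal{N}_{d}=\{\rho\mid\rho\bar\rho=1\}\ \text{ for $d$ odd},\qquad \mathcal{N}_{d}=\{\rho\mid \rho=\bar\rho,\ a(\rho)=0\}\ \text{ for $d$ even}.
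$$
The inclusions from left to right are clear. Conversely, take $\rho=1+cx^{j}+c'x^{j+1}+\cdots$ in the right-hand side, with $c\neq0$. Then
$$
\bar\rho=1+(-1)^{j}cx^{j}+(-1)^{j+1}(jc+c')x^{j+1}+\cdots .
$$
If $\rho\bar\rho=1$, then $j$ is odd and $jc+2c'=0$. So $c$ is even, and $\sigma=1+\frac{c}{2}x^{j}$ gives $\sigma/\bar\sigma=1+cx^{j}+\cdots$. If $\rho=\bar\rho$, then $j$ is even. For $\sigma=1+x^{j}$ one has $\sigma\bar\sigma=1+2x^{j}+\cdots$. For $j\geq4$ and $\sigma=1+x^{j-1}$ one has $\sigma\bar\sigma=1+(j-1)x^{j}+\cdots$. For $j=2$ the integer $c$ is even by assumption. In every case the leading term of $\rho$ can be removed using some $\sigma\equiv1\pmod{x^{j-1}}$. Iterating proves the claim.

By Lemma \ref{ribbon} and (\ref{duality}) in dimension $d+1$, slice knots realize the image of $\mathcal{N}_{d}$ in $W_{k}$. In the second case of (\ref{Ad}), Theorem \ref{known}$(iii)$ realizes the other coset of $\mathcal{N}_{d}$. Conversely, view a knot $J$ of dimension $d+1$ as a concordance ending at $K_{0}$. Then (\ref{duality}) gives the required symmetry of $\Delta_{J}$. The condition on $a(\Delta_{J})$ follows from Lemma \ref{epsilon} if $d\equiv2\pmod4$, and from Theorem \ref{known}$(iii)$ if $d\equiv0\pmod 4$.
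\end{proof}

\subsection{The punctured tower}

\begin{const}\label{punctured}
We allow $d\geq1$ here. Let $V\subset I$ be a finite union of closed intervals which contains a neighbourhood of $\partial I$, and let $P(V)=V\times I^{d-1}\times\frac12D^{2}$. We denote by $E(V)$, $CE(V)$ and $\wE(V)$ the spaces of embeddings, concordance embeddings and block embeddings of $P(V)$ in $N$, all standard near $P(V)\cap\partial N$. A subscript $d$ is added when needed.

Choose open intervals $B_{0},B_{1},\ldots$ with disjoint closures in the interior of $I$. For a finite set $S$, let $I_{S}=I\setminus\bigcup_{s\in S}B_{s}$ and $P_{S}=P(I_{S})$, and let $C_{S}$ be the closure of $N\setminus P_{S}$. For a contravariant functor $X$ of $V$, we set
$$
X_{S}:=X(I_{S}),\qquad X^{(k)}:=\holim_{S}X_{S}.
$$
The second notation is also used for any other diagram $S\mapsto X_{S}$. The following facts will be used throughout.
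\begin{itemize}[label=$\blacktriangleright$, leftmargin=*]
\item For $V\neq I$, the handle dimension of $P(V)$ relative to $P(V)\cap\partial N$ is at most $d-1=n-3$.
\item The manifold $C_{S}$ is obtained from $C$ by attaching a $2$-handle along a meridian for each $s\in S$. So $S\mapsto C_{S}$ is the strongly cocartesian cube generated by $S^{1}\to\ast$. For $S\neq\emptyset$, it is a wedge of $|S|-1$ two-spheres up to homotopy.
\item Each $P_{\{s\}}$ is a collar, so the three functors above are contractible on it. Whenever the spaces $X_{\{s\}}$ of a pointed diagram are contractible, $X^{(k)}$ depends only on the base components of the $X_{S}$.
\item For $d\geq2$, stacking along the last coordinate of $I^{d}$ makes the three functors into $H$-spaces, naturally in $V$. Connected $H$-spaces are group-like. By the previous item, $\pi_{0}E^{(k)}$ and $\pi_{0}\wE^{(k)}$ are groups. They are abelian for $d\geq3$. The map $K\mapsto[K]\in\pi_{0}E^{(k)}$ takes connected sums to sums.
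\end{itemize}
\end{const}

Given $j\geq1$, choose $j$ disjoint closed intervals in the interior of $I$. For $T\subset\{1,\ldots,j\}$, let $V_{T}$ be the union of the intervals indexed by $T$ with two small end intervals. We call $T\mapsto X(V_{T})$ the \textit{$j$-th slab cube} of $X$, and we write $Q_{i}\subset P$ for the slab over the $i$-th interval.

\begin{lmm}\label{layers}
Let $X\to Y$ be a map of isotopy invariant functors which are contractible on $V_{\emptyset}$, and let $c\geq0$. Assume that, for every $j\geq1$, the induced map of $j$-th slab cubes is a $(j+c)$-cartesian $(j+1)$-cube. Then $X^{(k)}\to Y^{(k)}$ is $c$-connected.
\end{lmm}

\begin{proof}
The space $X^{(j)}$ is the $j$-th Taylor approximation of $X$ evaluated on $I$ \cite[\S5.1]{GKW}. By the description of the layers in \cite[\S9]{We}, passing from $X^{(j-1)}$ to $X^{(j)}$ amounts to solving a lifting problem for $\partial\Delta^{j}\subset\Delta^{j}$ against the map from the initial vertex of the $j$-th slab cube to the homotopy limit of the other vertices. Hence $X^{(j)}\to X^{(j-1)}\times^{h}_{Y^{(j-1)}}Y^{(j)}$ is $c$-connected. We conclude by induction on $j$.
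\end{proof}

\begin{pro}\label{compare}
Two long knots have the same image in $\pi_{0}T_{k}Emb_{c}(\R^{d}\,;\,\R^{n})$ for all $k$ if and only if they have the same image in $\pi_{0}E^{(k)}$ for all $k$. For $d\geq3$, the two towers of sets are pro-isomorphic.
\end{pro}

\begin{proof}
Write $Emb(U)$ for the space of unframed embeddings of an open set $U\supset\partial I^{d}$ of $I^{d}$, standard near the boundary. Thickening $(I_{S}\times I^{d-1})\cup\partial I^{d}$, we obtain open sets $U_{S}$ whose complements are unions of disjoint closed sets indexed by $S$. Let $Emb^{(k)}=\holim_{S}Emb(U_{S})$. The normal bundle gives a fiber sequence $E^{(k)}\to Emb^{(k)}\to\Omega^{d}BSO(2)$. So $\pi_{0}E^{(k)}\to\pi_{0}Emb^{(k)}$ is injective, and it is bijective for $d\geq3$.

Since $T_{k}Emb$ is polynomial of degree at most $k$, there is a map
$$
Emb^{(k)}\longrightarrow\holim_{S}T_{k}Emb(U_{S})\simeq T_{k}Emb(I^{d}).
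$$
In the other direction, $U_{S}$ has handle codimension at least three, so $Emb(U_{S})\to T_{j}Emb(U_{S})$ is $(j+2-d)$-connected \cite{GW,GK}. For $j=k+d-1$, the map $Emb^{(k)}\to\holim_{S}T_{j}Emb(U_{S})$ is thus $1$-connected, and we obtain $\pi_{0}T_{k+d-1}Emb(I^{d})\to\pi_{0}Emb^{(k)}$. These maps preserve the classes of knots, and their composites are the transition maps of the towers.
\end{proof}

\section{The tower of concordances}

This section shows that the tower sees exactly the torsion of a concordance.

\begin{thm}\label{concordance}
For $d\geq1$, there are maps $\theta:\pi_{0}CE^{(k)}\to W_{k}$, compatible as $k$ varies, which send the class of a concordance $F$ to $\tau(F)$. For $d\geq2$ they are bijections.
\end{thm}

\begin{proof}
Construction \ref{det} and Proposition \ref{torsion} below provide $\theta$. For $d\geq2$, Proposition \ref{upper} identifies $\pi_{0}CE^{(k)}$ with an abelian group $\Pi_{k}$ generated by $k-1$ elements, and $\theta$ is a homomorphism on $\Pi_{k}$ by construction. It is surjective by Lemma \ref{ribbon}. Since $W_{k}\cong\Z^{k-1}$, it is an isomorphism.
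\end{proof}

\subsection{Passage to algebraic $K$-theory}

We recall the results that we need. For a submanifold $Q\subset M$, let $CE(Q\,;\,M)$ be the space of concordance embeddings.

\begin{thm}[{\cite{Go90} and \cite[\S2]{GKK}}]\label{stability}
Let $Q,Q_{1},\ldots,Q_{r}$ be disjoint compact submanifolds of an $m$-manifold $M$, of handle dimensions $q,q_{1},\ldots,q_{r}\leq m-3$ relative to their intersections with $\partial M$. Set $\Sigma=\sum_{i}(m-q_{i}-2)$.
\begin{enumerate}[label=$(\roman*)$, leftmargin=*, itemsep=0pt]
\item The $r$-cube $T\mapsto CE(Q\,;\,M\setminus\bigcup_{i\in T}Q_{i})$ is $(m-q-2+\Sigma)$-cartesian.
\item The stabilization map from this cube to the same cube for $Q\times I\subset M\times I$ is a $(2m-q-5+\Sigma)$-cartesian $(r+1)$-cube.
\end{enumerate}
\end{thm}

\noindent By $(i)$ with $r=0$, the spaces $CE(V)$ are connected for $V\neq I$. By isotopy extension, the total fiber of the $j$-th slab cube of $CE$ is that of the $(j-1)$-cube $T\mapsto CE(Q_{j}\,;\,N\setminus\bigcup_{i\in T}Q_{i})$. Here $q=q_{i}=n-3$ and $\Sigma=j-1$. We obtain:
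\begin{gather}
\text{the $j$-th slab cube of $CE$ is $j$-cartesian,}\label{est1}\\
\text{the stabilization map of this cube is $(j+n-3)$-cartesian.}\label{est2}
\end{gather}

Let $H(M)$ be the space of $h$-cobordisms on $M$ and let $\mathcal{H}(M)$ be its stabilization. Let $Wh(X)$ and $Wh^{PL}(X)$ be the cofibers of $\Sigma^{\infty}_{+}X\to A(X)$ and of the assembly map $X_{+}\wedge A(\ast)\to A(X)$. Let $\wWh(X)$ be the fiber of $Wh(X)\to Wh(\ast)$.

\begin{thm}[{\cite{Wa,WJR} for $(i)$ and $(ii)$; \cite{BCCGHM,Go92,Go03} for $(iii)$}]\label{waldhausen}
\leavevmode
\begin{enumerate}[label=$(\roman*)$, leftmargin=*, itemsep=0pt]
\item There is an equivalence $\mathcal{H}(M)\simeq\Omega^{\infty+1}Wh(M)$, natural for inclusions of codimension zero.
\item A finite polyhedron $Y$ with a retraction onto $X$ has a class in $\Omega^{\infty}(X_{+}\wedge A(\ast))$ which lifts its class in $\Omega^{\infty}A(X)$ and is natural for pushouts along maps $X\to X'$. If $Y$ is an $h$-cobordism on $X$, then its image in $\Omega^{\infty+1}Wh^{PL}(X)$ is given by this class, together with the null-homotopy in $A(X)$ provided by the equivalence $X\to Y$.
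\item The Goodwillie tower of $\wWh$ converges on simply connected spaces. Its first layer vanishes, and for $j\geq2$ its $j$-th layer is $D_{j}(X)=\Sigma\big((\Sigma^{-1}\Sigma^{\infty}X)^{\wedge j}\big)_{h\Z/j}$.
\end{enumerate}
\end{thm}

For $S\neq\emptyset$, the exterior of a concordance of $P_{S}$ is an $h$-cobordism on $C_{S}$. When $S$ grows, this cobordism is extended by a product, and its extension to $N$ is $N\times I$. This gives maps, natural in $S$,
\begin{equation}\label{toWh}
CE_{S}\longrightarrow\hofib\big(H(C_{S})\to H(N)\big)\longrightarrow\Omega^{\infty+1}\wWh(C_{S}).
\end{equation}
The first one is an equivalence by isotopy extension, and it is compatible with stabilization. The second one becomes an equivalence after stabilization.

\begin{pro}\label{upper}
The abelian group $\Pi_{k}:=\pi_{1}\holim_{S}\wWh(C_{S})$ is generated by $k-1$ elements. For $d\geq2$, the map $\pi_{0}CE^{(k)}\to\Pi_{k}$ induced by (\ref{toWh}) is a bijection.
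\end{pro}

\begin{proof}
Apply $\holim_{S}$ to the Goodwillie tower of $\wWh(C_{S})$. If $2\leq j\leq k$, the functor $D_{j}$ takes the strongly cocartesian $(k+1)$-cube $C_{S}$ to a cartesian cube. Therefore
$$
\holim_{S}D_{j}(C_{S})\simeq D_{j}(S^{1})=\Sigma\,\Sigma^{\infty}_{+}B\Z/j,
$$
whose $\pi_{1}$ is $\Z$. If $j>k$, the spectra $D_{j}(C_{S})$ are $(j+1)$-connective. The indexing poset has dimension $k$, so their homotopy limit is $(j+1-k)$-connective and has trivial $\pi_{1}$. These connectivities tend to infinity with $j$. Hence $\Pi_{k}$ has a filtration with $k-1$ cyclic quotients.

By (\ref{est2}) and Lemma \ref{layers}, the stabilization map of $CE^{(k)}$ is $(n-3)$-connected. The later stabilization maps are of the same form, with larger $n$. For $n\geq4$ they are all bijective on $\pi_{0}$. Stabilization commutes with the finite homotopy limit over $S$, and the result follows from (\ref{toWh}).
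\end{proof}

\subsection{The determinant}

\begin{const}\label{det}
Let $R_{S}$ be the derived tensor product over $\Lambda$ of $|S|$ copies of $\Z=\Lambda/x$, regarded as a simplicial commutative ring. Thus $R_{\emptyset}=\Lambda$. The total fiber of the cube $S\mapsto R_{S}$ is the tensor product of $k+1$ copies of the ideal $x\Lambda$, so
$$
\holim_{S}R_{S}\simeq\Lambda/x^{k+1}.
$$
The tautological rank one local system of $\Lambda$-modules on $C\simeq S^{1}$ becomes trivial after base change to $\Z$. As $C_{S}$ and $R_{S}$ are both iterated pushouts, it extends to compatible rank one local systems of $R_{S}$-modules on the spaces $C_{S}$. Taking chains with these coefficients, and then the determinant \cite[\S3]{STV}, gives maps
$$
\Omega^{\infty}A(C_{S})\longrightarrow\Omega^{\infty}K(R_{S})\longrightarrow Pic(R_{S}),
$$
natural in $S$. Since $\Omega Pic=GL_{1}$ commutes with limits, we obtain a homomorphism
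\begin{equation}\label{detmap}
\pi_{1}\holim_{S}A(C_{S})\longrightarrow(\Lambda/x^{k+1})^{\times}.
\end{equation}
By excision, $\holim_{S}(C_{S})_{+}\wedge A(\ast)\simeq C_{+}\wedge A(\ast)$. The group $\pi_{0}(C_{+}\wedge A(\ast))=\Z$ injects into $\pi_{0}\holim_{S}A(C_{S})$, as one sees by mapping to $A(\ast)$. So $\pi_{1}\holim_{S}Wh^{PL}(C_{S})$ is the quotient of the source of (\ref{detmap}) by the image of $\pi_{1}(C_{+}\wedge A(\ast))$. On this image, (\ref{detmap}) factors through $\Lambda^{\times}=\pm t^{\Z}$. We define $\theta$ as the composite
$$
\pi_{0}CE^{(k)}\longrightarrow\Pi_{k}\longrightarrow\pi_{1}\holim_{S}Wh^{PL}(C_{S})\longrightarrow W_{k}.
$$
\end{const}

\begin{pro}\label{torsion}
For every concordance $F$, one has $\theta([F])=\tau(F)$ in $W_{k}$.
\end{pro}

\begin{proof}
The exterior $C_{F}$ retracts onto $C\simeq S^{1}$, and the $h$-cobordism associated with $F$ on $C_{S}$ is the pushout $C_{F}\cup_{C}C_{S}$. By Theorem \ref{waldhausen}$(ii)$, the image of $F$ in $\holim_{S}\Omega^{\infty+1}Wh^{PL}(C_{S})$ is given by the class of $C_{F}$ in $\Omega^{\infty}(C_{+}\wedge A(\ast))$, together with the null-homotopies of its images in the $A(C_{S})$.

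This class is null-homotopic because $\chi(C_{F},C)=0$. A choice of null-homotopy produces a loop in $\holim_{S}\Omega^{\infty}A(C_{S})$, and $\theta([F])$ is the image of this loop under (\ref{detmap}). That image is the ratio of two trivializations of the determinant of $C_{*}(C_{F},C\,;\,\Lambda/x^{k+1})$. The first is defined over $\Lambda$, so it agrees up to $\pm t^{\Z}$ with the trivialization given by a basis of cells. The second is the limit of the trivializations given by acyclicity over the rings $R_{S}$. By naturality, it is the one given by acyclicity over $\Lambda/x^{k+1}$. Their ratio is the torsion.
\end{proof}

\begin{cor}\label{boundary}
Let $d\geq2$.
\begin{enumerate}[label=$(\roman*)$, leftmargin=*, itemsep=0pt]
\item There is a map $\Delta:\pi_{0}E_{d}^{(k)}\to W_{k}$ with $\Delta([K])=\Delta_{K}$.
\item There is a homomorphism $b_{k}:W_{k}\to\pi_{0}E_{d}^{(k)}$ with $b_{k}(\tau(F))=[r(F)]$. Its image is the image of $\pi_{0}CE_{d}^{(k)}$.
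\item The kernel of $b_{k}$ is $\Delta(\pi_{0}E^{(k)}_{d+1})$.
\end{enumerate}
\end{cor}

\begin{proof}
An embedding of $P_{S}$ is a concordance embedding in dimension $d-1$. Composing $E_{d}^{(k)}\to CE_{d-1}^{(k)}$ with $\theta$ gives $(i)$. For $(ii)$, put $b_{k}=r\circ\theta^{-1}$. It is additive because every class is represented by a concordance and $\tau$ is multiplicative. Finally, $(iii)$ follows from the fiber sequence $E^{(k)}_{d+1}\to CE^{(k)}_{d}\to E^{(k)}_{d}$.
\end{proof}

\begin{rmk}\label{classical}
For $d=1$, the estimate (\ref{est2}) is one degree short of what Proposition \ref{upper} needs. This is consistent with the existence of classical ribbon knots with trivial Alexander polynomial and non-trivial finite type invariants.
\end{rmk}

\section{The tower of block embeddings}

We now assume $d\geq3$. We show that, modulo concordances, the tower sees exactly the invariant $\nu$.

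\begin{thm}\label{block}
Let $d\geq3$ and let $K$, $K'$ be long knots.
\begin{enumerate}[label=$(\roman*)$, leftmargin=*, itemsep=0pt]
\item If $\nu(K)=\nu(K')$, then $[K]-[K']\in b_{k}(W_{k})$. The converse holds for $k\geq4$.
\item Every element in the image of $\pi_{0}E^{(k+3)}\to\pi_{0}E^{(k)}$ is the class of a long knot.
\end{enumerate}
\end{thm}

\noindent The proof is given at the end of the section, after three propositions.

\subsection{From embeddings to block embeddings}

\begin{pro}\label{hatcher}
The kernel of $\pi_{0}E^{(k)}\to\pi_{0}\wE^{(k)}$ is $b_{k}(W_{k})$.
\end{pro}

\begin{proof}
Let $\F_{d}(V)=\hofib(E_{d}(V)\to\wE_{d}(V))$, for $V\neq I$. Spaces of block concordance embeddings are contractible. So the restriction to the end of a concordance gives a fiber sequence, natural in $V$,
\begin{equation}\label{hseq}
\F_{d+1}(V)\longrightarrow CE_{d}(V)\longrightarrow\F_{d}(V).
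\end{equation}
The second map is onto on $\pi_{0}$, since a $1$-simplex of block embeddings starting at the inclusion is a concordance. In particular, all these spaces are connected $H$-spaces. By Corollary \ref{boundary}$(ii)$, it suffices to prove that $CE^{(k)}\to\F^{(k)}$ is $0$-connected.

The slab cubes split. Indeed, choose embeddings $N\to N\setminus Q_{i}$ which are supported over disjoint subintervals of $I$ and are isotopic to the identity with the same supports. Composing with the $i$-th one and adding the standard slab $Q_{i}$ gives a homotopy section of the map which forgets $Q_{i}$. These sections commute with one another, with the other forgetful maps and with (\ref{hseq}). Consequently, the $i$-th homotopy group of the total fiber of the $j$-th slab cube of a term $X$ of (\ref{hseq}) is a natural direct summand $\pi_{i}^{j}X$ of the $i$-th homotopy group of the initial vertex. We obtain exact sequences
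$$
\pi_{i}^{j}CE_{d}\longrightarrow\pi_{i}^{j}\F_{d}\longrightarrow\pi_{i-1}^{j}\F_{d+1}\qquad(i\geq1),
$$
and $\pi_{0}^{j}\F_{d}=0$ for all $d$. By (\ref{est1}), one has $\pi_{i}^{j}CE_{d}=0$ for $i<j$. Induction on $i$, for all $d$ at once, gives $\pi_{i}^{j}\F_{d}=0$ for $i<j$. It follows that $\pi_{j}^{j}CE_{d}\to\pi_{j}^{j}\F_{d}$ is onto. So the map of $j$-th slab cubes is $j$-cartesian, and Lemma \ref{layers} applies with $c=0$.
\end{proof}

\subsection{Homotopy automorphisms of the exteriors}

Let $M_{S}=BhAut_{\partial}(C_{S})$. Extension by the identity makes it a functor of $S$.

\begin{lmm}\label{wedge}
\begin{enumerate}[label=$(\roman*)$, leftmargin=*, itemsep=0pt]
\item For a pointed space $Z$ and $k\geq0$, let $Z^{[k]}=\holim_{S}\bigvee_{S}Z$. The map $Z^{[k+1]}\to Z^{[k]}$ is null-homotopic.
\item Let $C^{(k)}=\holim_{S}C_{S}$. The map $\pi_{i}C^{(k+1)}\to\pi_{i}C^{(k)}$ is zero for $i\geq2$.
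\end{enumerate}
\end{lmm}

\begin{proof}
The space $Z^{[k+1]}$ is the homotopy pullback of
$$
Z^{[k]}\longrightarrow\holim_{S}\Big(\bigvee_{S}Z\vee Z\Big)\longleftarrow Z .
$$
Collapsing the last summand is a retraction of the left map, and it sends $Z$ to the base point. This proves $(i)$.

For $(ii)$, the homotopy fiber of the fold map $\bigvee_{S}BS^{1}\to BS^{1}$ is the iterated pushout of $|S|$ copies of $S^{1}\to\ast$, that is, $C_{S}$. So $C^{(k)}$ is the homotopy fiber of $(BS^{1})^{[k]}\to BS^{1}$. For $i\geq2$, the group $\pi_{i}C^{(k)}$ thus injects into $\pi_{i}(BS^{1})^{[k]}$, and $(i)$ applies.
\end{proof}

\begin{pro}\label{poincare}
For all $i\geq0$, the map $\pi_{i}M^{(k+3)}\to\pi_{i}M^{(k)}$ is trivial.
\end{pro}

\begin{proof}
Write $C_{S}=C'_{S}\times I$, where $C'_{S}$ is the exterior in dimension $d-1$. Then $hAut_{\partial}(C_{S})\simeq\Omega\,hAut_{\partial}(C'_{S})$, so $M_{S}$ is naturally equivalent to the identity component of $Map_{\partial}(C'_{S}\,;\,C'_{S})$. The latter space is contractible when $|S|=1$, so we may use it in place of $M_{S}$ to compute $M^{(k)}$. Restricting maps to the $2$-handles gives a fiber sequence, natural in $S$,
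$$
Map_{\partial}(C'_{\emptyset}\,;\,C'_{S})\longrightarrow Map_{\partial}(C'_{S}\,;\,C'_{S})\longrightarrow\prod_{s\in[k]}Y^{s}_{S}.
$$
Here $Y^{s}_{S}$ is a point if $s\notin S$. If $s\in S$, it is the space of maps from the $s$-th handle $D^{2}\times D^{d-1}$ to $C'_{S}$ which are fixed on $D^{2}\times\partial D^{d-1}$, so $Y^{s}_{S}\simeq\Omega^{d-1}C'_{S}$.

Since $C'_{\{s\}}$ is contractible, one has $C'_{\{s\}\cup T}\simeq\bigvee_{T}S^{2}$, naturally in $T\subset[k]\setminus\{s\}$. Therefore
$$
\holim_{S}Y^{s}_{S}\simeq\Omega\holim_{\emptyset\neq T\subset[k]\setminus\{s\}}Y^{s}_{\{s\}\cup T}\simeq\Omega^{d}\big((S^{2})^{[k-1]}\big).
$$
By Lemma \ref{wedge}$(i)$, one transition map kills all the homotopy of the limit of the base.

The limit of the fiber is $Map_{\partial}(C'_{\emptyset}\,;\,C^{(k)})$. The manifold $C'_{\emptyset}=S^{1}\times D^{d}$ is obtained from its boundary by attaching a $d$-cell and a $(d+1)$-cell. This limit is thus the total space of a fibration with base $\Omega^{d}C^{(k)}$ and fiber $\Omega^{d+1}C^{(k)}$. By Lemma \ref{wedge}$(ii)$, two further transition maps kill its homotopy.
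\end{proof}

\subsection{Surgery}

For a compact $n$-manifold $X$, let $\mathcal{S}(X)$ be its block structure space relative to the boundary, and let $\mathcal{N}(X)=Map_{*}(X/\partial X\,;\,G/O)$. The surgery fibration $\mathcal{S}(X)\to\mathcal{N}(X)\to\mathbb{L}_{n}(\Z[\pi_{1}X])$ is natural for inclusions of codimension zero \cite{Qu,Wall}. For $S\neq\emptyset$, both $C_{S}$ and $N$ are simply connected, and $n\geq5$. Hence
\begin{equation}\label{pipi}
\hofib\big(\mathcal{S}(C_{S})\to\mathcal{S}(N)\big)\simeq\hofib\big(\mathcal{N}(C_{S})\to\mathcal{N}(N)\big)\simeq\Omega Map_{*}\big(P_{S}/(P_{S}\cap\partial N)\,;\,G/O\big).
\end{equation}

\begin{pro}\label{surgery}
There is a fiber sequence $\Omega^{d+1}(G/O)\to\wE^{(k)}\to M^{(k)}$, and the transition maps induce the identity on the fiber. The image of a long knot $K$ in $\pi_{0}\wE^{(k)}$ is the image of $\nu(K)$.
\end{pro}

\begin{proof}
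All the diagrams below are contractible when $|S|=1$, so only base components matter. By block isotopy extension in handle codimension three, taking exteriors identifies the base component of $\wE_{S}$ with that of
$$
\hofib\big(B\widetilde{Diff}_{\partial}(C_{S})\to B\widetilde{Diff}_{\partial}(N)\big).
$$
This space maps to $M_{S}$. Since $hAut_{\partial}(N)$ is contractible, the fiber of this map has the same base component as the left-hand side of (\ref{pipi}). For $k\geq1$, the sets $P_{\{s\}}$ cover $P$, and their intersections are the $P_{S}$. So the homotopy colimit of the spaces $P_{S}/(P_{S}\cap\partial N)$ is $P/(P\cap\partial N)\simeq S^{d}$. Thus the homotopy limit of (\ref{pipi}) is
$$
\hofib\big(\mathcal{N}(C)\to\mathcal{N}(N)\big)\simeq\Omega^{d+1}(G/O).
$$

Let $K$ be a knot. For $S\neq\emptyset$, the exterior of $K(P_{S})$ is simply connected. So $c_{K}:C_{K}\to C$ extends by the identity to a homotopy equivalence from this exterior to $C_{S}$. It extends further to a self-map of $N$, which is canonically homotopic to the identity. These data are compatible as $S$ varies, and they lift $[K]$ to the homotopy limit of the left-hand side of (\ref{pipi}). The normal invariants of the extensions come from the normal invariant of $c_{K}$. Finally, $C/\partial C\simeq S^{n}\vee S^{d+1}$, and restriction to the Seifert disc identifies $\pi_{0}\hofib(\mathcal{N}(C)\to\mathcal{N}(N))$ with $\pi_{d+1}(G/O)$. So the lift represents $\nu(K)$.
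\end{proof}

\begin{proof}[Proof of Theorem \ref{block}]
By Proposition \ref{hatcher}, the difference $[K]-[K']$ lies in $b_{k}(W_{k})$ if and only if the two knots agree in $\pi_{0}\wE^{(k)}$. By Proposition \ref{surgery}, this means that $\nu(K)$ and $\nu(K')$ are in the same orbit of $\pi_{1}M^{(k)}$. The action of this group factors through $\pi_{1}M^{(1)}$, so it is trivial for $k\geq4$ by Proposition \ref{poincare}. This proves $(i)$.

Let $y\in\pi_{0}E^{(k)}$ come from $\pi_{0}E^{(k+3)}$. Its image in $\pi_{0}M^{(k)}$ is trivial, so its image in $\pi_{0}\wE^{(k)}$ comes from $\pi_{d+1}(G/O)$. As $\nu$ is surjective, this image is that of a knot $K$. Then $y-[K]$ lies in $b_{k}(W_{k})$, and it is the class of a slice knot by Lemma \ref{ribbon}. This proves $(ii)$.
\end{proof}

\section{Application to the classification of long knots}

We return to the general case $d\geq2$. We first compute the closure of the set of knots in the limit of the tower, and then we read off the classification.

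\subsection{The group of components}

Let $\K_{k}\subset\pi_{0}E^{(k)}$ be the set of classes of long knots. It is an abelian group, because the sum of a knot and its mirror image is slice, and the classes of slice knots form the group $b_{k}(W_{k})$. By Proposition \ref{compare}, the group $\widehat{\K}_{d}:=\lim_{k}\K_{k}$ is the closure of the set of knots in $\lim_{k}\pi_{0}T_{k}Emb_{c}(\R^{d}\,;\,\R^{d+2})$.

\begin{thm}\label{group}
For $d\geq2$, there is an exact sequence
$$
0\longrightarrow W/\A_{d}\overset{b}{\longrightarrow}\widehat{\K}_{d}\overset{\nu}{\longrightarrow}\pi_{d+1}(G/O)\longrightarrow0,
$$
in which $b(\tau(F))=[r(F)]$. The Alexander polynomial extends to a homomorphism $\Delta:\widehat{\K}_{d}\to W$ such that $\Delta(b(\rho))=\rho\bar\rho^{\,(-1)^{d+1}}$. For $d\geq3$, one has $\widehat{\K}_{d}=\lim_{k}\pi_{0}T_{k}Emb_{c}(\R^{d}\,;\,\R^{d+2})$.
\end{thm}

\begin{proof}
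For $k\geq4$ there is an exact sequence
$$
0\longrightarrow W_{k}/\ker b_{k}\longrightarrow\K_{k}\overset{\nu}{\longrightarrow}\pi_{d+1}(G/O)\longrightarrow0 .
$$
For $d\geq3$, this is Theorem \ref{block}$(i)$ together with the surjectivity of $\nu$. For $d=2$, it holds because $\pi_{3}(G/O)=0$ and every knot is slice, the group $Diff_{\partial}(I^{2})$ being connected. The tower on the left has surjective transition maps, so the sequence remains exact in the limit.

Let $\A_{d,k}$ be the image of $\A_{d}$ in $W_{k}$. By Proposition \ref{realize}, it is the set of values of $\Delta$ on knots of dimension $d+1$. So $\A_{d,k}\subset\ker b_{k}$ by Corollary \ref{boundary}$(iii)$. Conversely, an element of $\ker b_{k+3}$ has the form $\Delta(y)$ with $y\in\pi_{0}E^{(k+3)}_{d+1}$. Since $d+1\geq3$, Theorem \ref{block}$(ii)$ shows that $y$ becomes the class of a knot at stage $k$. Hence $\ker b_{k+3}$ maps into $\A_{d,k}$. The towers $W_{k}/\ker b_{k}$ and $W_{k}/\A_{d,k}$ are therefore pro-isomorphic. As $\A_{d}$ is closed in $W$, their limit is $W/\A_{d}$.

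The statement about $\Delta$ follows from Corollary \ref{boundary}$(i)$, Lemma \ref{ribbon} and (\ref{duality}). The last assertion follows from Theorem \ref{block}$(ii)$ and Proposition \ref{compare}.
\end{proof}

\subsection{The knots identified by the tower}

\begin{thm}\label{classification}
Let $K$ and $K'$ be long knots $\R^{d}\to\R^{d+2}$ with $d\geq2$. The following are equivalent.
\begin{enumerate}[label=$(\roman*)$, leftmargin=*, itemsep=0pt]
\item There is $g\in Diff_{\partial}(I^{d})$ such that $K\circ g$ and $K'$ have the same image in $\pi_{0}T_{k}Emb_{c}(\R^{d}\,;\,\R^{d+2})$ for all $k$.
\item One has $\Delta_{K}=\Delta_{K'}$. Moreover, $\sign(K)=\sign(K')$ if $d\equiv3\pmod4$, and $\varepsilon(K)=\varepsilon(K')$ if $d\equiv2\pmod4$.
\end{enumerate}
\end{thm}

\begin{proof}
Both conditions are unchanged if $K$ or $K'$ is reparametrized, and $(i)$ means that $[K]+[K_{0}\circ g]=[K']$ in $\widehat{\K}_{d}$.

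Suppose that $d$ is odd. If $(i)$ holds, we apply $\Delta$ and $\nu$, and Theorem \ref{known}$(i)$ gives $(ii)$. If $(ii)$ holds, then $\nu(K)$ and $\nu(K')$ have the same surgery obstruction, so we can reparametrize $K$ to arrange $\nu(K)=\nu(K')$. Then $[K]-[K']=b(\rho)$ for some $\rho\in W$, and $\rho\bar\rho=\Delta_{K}/\Delta_{K'}=1$. So $\rho\in\A_{d}$ and $[K]=[K']$.

Suppose that $d$ is even. By Theorem \ref{known}$(ii)$, we may assume that $K=r(F)$ and $K'=r(F')$. Put $\rho=\tau(F)/\tau(F')$, so that
$$
[K]-[K']=b(\rho),\qquad \Delta_{K}/\Delta_{K'}=\rho/\bar\rho .
$$
Assume $(ii)$. Then $\rho=\bar\rho$. If $d\equiv2\pmod4$, Lemma \ref{epsilon} gives $a(\rho)=0$. If $d\equiv0\pmod4$ and $a(\rho)=1$, we add to $F$ the concordance of Theorem \ref{known}$(iii)$. This only reparametrizes $K$, and it makes $a(\rho)=0$ while keeping $\rho$ symmetric. In both cases $\rho\in\A_{d}$, which proves $(i)$.

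Assume $(i)$. Then $\Delta_{K}=\Delta_{K'}$, and it remains to treat $\varepsilon$ when $d\equiv2\pmod4$. Applying $\nu$ gives $\nu(K_{0}\circ g)=0$, so $K_{0}\circ g=r(F'')$ by Theorem \ref{known}$(i)$ and $(ii)$. Then $\rho\,\tau(F'')$ lies in $\A_{d}$, and $a$ vanishes on it. By Lemma \ref{epsilon}, one has $a(\tau(F''))=\varepsilon(K_{0})=0$ and $a(\rho)=\varepsilon(K)-\varepsilon(K')$. Hence $\varepsilon(K)=\varepsilon(K')$.
\end{proof}

\begin{cor}
The image of a long $2$-knot in the tower depends only on its first Alexander module. In particular, $2$-knots which are topologically isotopic have the same image at every stage. The spun trefoil has order two in $\widehat{\K}_{2}$.
\end{cor}

\begin{proof}
Let $\mathfrak{M}$ be the first Alexander module and let $\Delta_{1}$ be its order. Duality gives $\Delta_{K}=\Delta_{1}/\bar\Delta_{1}$, and $H_{1}(\Sigma_{2}(K))=\mathfrak{M}/(t+1)\mathfrak{M}$. Reparametrization plays no role for $d=2$, so Theorem \ref{classification} gives the first two assertions. The spun trefoil has $\mathfrak{M}=\Lambda/(t^{2}-t+1)$. Thus $\Delta_{K}=1$ and $|H_{1}(\Sigma_{2}(K))|=3$, while the corresponding order for $K\#K$ is $9$.
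\end{proof}

\begin{cor}
Let $d\geq5$. The homomorphism $\Theta_{d+1}\cong\pi_{0}Diff_{\partial}(I^{d})\to\widehat{\K}_{d}$ given by $g\mapsto[K_{0}\circ g]$ has kernel $bP_{d+2}$ if $d\equiv2\pmod4$, and it is injective otherwise.
\end{cor}

\begin{proof}
By Theorem \ref{known}$(i)$, the kernel is contained in $bP_{d+2}$, which is zero for $d$ odd. Let $d$ be even and $\Sigma_{g}\in bP_{d+2}$. Then $K_{0}\circ g=r(F)$, and $\tau(F)$ is symmetric by (\ref{duality}). If $d\equiv2\pmod4$, then $a(\tau(F))=0$ by Lemma \ref{epsilon}, so $\tau(F)\in\A_{d}$ and the class vanishes. If $d\equiv0\pmod4$ and $\Sigma_{g}$ is not standard, then it is an exotic Kervaire sphere and $a(\tau(F))=1$. So $\tau(F)\notin\A_{d}$ and the class is non-zero.
\end{proof}

\end{document}
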